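# Concordant metrics of positive scalar curvature are stably isotopic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that concordant metrics of positive scalar curvature on a closed manifold become isotopic after taking the product with any closed manifold of dimension at least three, for instance a flat 3-torus. There is no hypothesis on the concordance, the dimension or the fundamental group. We prove the analogous statement for families. As a consequence, all homotopy groups of the Bott-stabilised space of positive scalar curvature metrics are Stolz's $R$-groups with the Bott manifold inverted. In particular, they are 8-periodic. For orientable manifolds of dimensions 4 to 7, we show that concordance is exactly the same relation as isotopy after multiplication by $T^3$.

## 1. Introduction

Let $\mathcal R^+(M)$ be the space of metrics of positive scalar curvature (psc) on a closed manifold $M^n$. Two such metrics $g_0,g_1$ are *isotopic* if they lie in the same path component. They are *concordant* if some psc metric on $M\times\mathbb R$ equals $g_0+dt^2$ for $t\ll0$ and $g_1+dt^2$ for $t\gg0$.

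Isotopic metrics are concordant. The converse is a long-standing problem [RS]. It matters because surgery theory classifies concordance classes: for $n\ge5$, Stolz [St] showed that they form a torsor over a bordism group $R_{n+1}(\gamma_M)$. Here $\gamma_M$ records the fundamental group and the first two Stiefel–Whitney classes. The question, together with its version for families, is therefore whether surgery theory describes the space $\mathcal R^+(M)$ itself.

### Previous results

- Walsh [W1] proved that concordance implies isotopy for concordances built by Gromov–Lawson surgery, when $M$ is simply connected and $n\geq5$. In [W2] he extended the construction across birth–death singularities and, under similar hypotheses, showed that its isotopy class does not depend on the Morse function.
- Ruberman [Ru] showed that concordance does not imply isotopy when $n=4$.
- For arbitrary concordances, a solution was announced in [Bo], but see its erratum. The later literature treats the case $n\ge5$ as open [ERW2, §9].
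- Botvinnik, Ebert and Randal-Williams [BERW, ERW1] obtained strong lower bounds for the homotopy groups of $\mathcal R^+(M)$ from index theory.

To describe the last results, let $(B,h_B)$ be a simply connected Ricci-flat spin 8-manifold with $\hat A(B)=1$, as constructed by Joyce [Jo]. Following [ERW1], put
$$\mathcal R^+(M)[B^{-1}]=\operatorname{hocolim}\big(\mathcal R^+(M)\xrightarrow{+h_B}\mathcal R^+(M\times B)\xrightarrow{+h_B}\cdots\big).$$
Suppose $M$ is spin of even dimension, and $\pi_1M$ is torsion-free and satisfies the Baum–Connes conjecture. Then $\pi_k$ of this space surjects onto $KO_{n+k+1}(C_r^*\pi_1M)$ [ERW1, Theorem B]. To my knowledge, no upper bound for these homotopy groups was known.

### New results

**Theorem A.** *Let $g_0,g_1$ be concordant psc metrics on a closed manifold $M$. Let $N$ be any closed manifold of dimension at least $3$, and let $h_0$ be any metric on $N$ for which $g_0+h_0$ and $g_1+h_0$ are psc. Then $g_0+h_0$ and $g_1+h_0$ are isotopic.*

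The manifold $N$ need not admit psc. It may be a flat $T^3$, a K3 surface, or a suitably scaled hyperbolic manifold. So no invariant that survives even one such product can distinguish isotopy from concordance.

For the family version, fix $g\in\mathcal R^+(M)$. Consider the psc metrics on $M\times\mathbb R^k$ that equal $g+|dx|^2$ outside a compact set. Let $\tilde\pi_k(M,g)$ be the set of their concordance classes, where concordances must equal $g+|dx|^2+dt^2$ for large $|x|$; compare [Ga, He]. There is a natural map
$$\sigma:\pi_k(\mathcal R^+(M),g)\to\tilde\pi_k(M,g),\qquad [(g_x)_{x\in\mathbb R^k}]\mapsto[g_{x/L}+|dx|^2]\quad(L\gg0).$$
Here $g_x$ is a smooth family equal to $g$ for large $|x|$. Concordance implies isotopy exactly when $\sigma$ is injective for $k=0$.

**Theorem B.** *Let $N$ be a product of $p$ closed manifolds, each of dimension at least $3$. Let $h_0$ be a metric on $N$ with $\operatorname{scal}h_0\ge0$.*

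1. *If $p\ge k$, then $\xi\times h_0$ lies in the image of $\sigma$ for every $\xi\in\tilde\pi_k(M,g)$.*
2. *If $p\ge k+1$ and $\sigma(\alpha_0)=\sigma(\alpha_1)$, then $\alpha_0\times h_0=\alpha_1\times h_0$ in $\pi_k(\mathcal R^+(M\times N),g+h_0)$.*

Write $R_m(\gamma)[B^{-1}]=\operatorname{colim}_jR_{m+8j}(\gamma)$, where the maps are multiplication by $B$.

**Theorem C.** *For every closed connected psc manifold $(M^n,g)$ and every $k\ge0$, there is a bijection*
$$\pi_k\big(\mathcal R^+(M)[B^{-1}],g\big)\;\cong\;R_{n+k+1}(\gamma_M)[B^{-1}].$$
*It is a group isomorphism for $k\ge1$. In particular, these homotopy groups depend only on $\gamma_M$ and on $n+k$ modulo $8$. If the universal cover of $M$ is not spin, then $\mathcal R^+(M)[B^{-1}]$ is weakly contractible.*

Where minimal hypersurfaces are generically smooth, Theorem A has a converse.

**Theorem D.** *Let $M$ be closed, connected and orientable, with $4\le n\le7$. Let $h_0$ be the standard flat metric on $T^3$. For $g_0,g_1\in\mathcal R^+(M)$, the following are equivalent:*

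1. *$g_0$ and $g_1$ are concordant;*
2. *$g_0+h_0$ and $g_1+h_0$ are isotopic;*
3. *$g_0+h_0$ and $g_1+h_0$ are concordant.*

Rosenberg's $S^1$-stability conjecture [Ro, Conjecture 1.24] says that $M$ admits psc if $M\times S^1$ does, for $n\neq4$. Our method gives a stable form of it in all dimensions, without spinors or minimal hypersurfaces.

**Corollary E.** *If $M\times S^1$ admits a psc metric, then so does $M\times N$ for every closed $N$ of dimension at least $3$.*

These results do not settle the unstabilised concordance problem, and they do not compute Stolz's groups in the spin case.

### The method

As in [W1, W2], we build metrics one critical point at a time from a Morse function. The difference is that our Morse function $f$ lives on the auxiliary factor $N$, and its indices are unrestricted. We make no attempt to simplify the concordance $G$. Instead we pull it back along
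$$\mathrm{id}\times(f+s):M\times N\to M\times\mathbb R$$
and add a tensor on $N$ to make the result a metric. As $s$ increases, the concordance sweeps across $N$ and replaces $g_0$ by $g_1$. The main point is that this can be done with an arbitrarily small loss of scalar curvature, even at the critical points of $f$.

The proofs of A, B and E are self-contained. Theorems C and D use Stolz's theorem, and Theorem D also uses generic regularity of minimal hypersurfaces.

## 2. Three lemmas

The first lemma is the standard slow-variation estimate; compare [GL].

**Lemma 2.1.** *Let $(e_u)$ be a smooth family of metrics on $Z$, with $u$ in a compact region of a Euclidean space. Assume it is independent of $u$ outside a compact subset of $Z$. Let $(Y,G)$ be a Riemannian manifold and $\phi$ a smooth map from $Y$ to the parameter region. Then on $Y\times Z$,*
$$\big|\operatorname{scal}(G+e_\phi)-\operatorname{scal}G-\operatorname{scal}e_\phi\big|\le C\big(|d\phi|_G^2+|\Delta_G\phi|\big),$$
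*where $C$ depends only on the family.*

*Proof.* Put $e=e_\phi$. The projection to $Y$ is a Riemannian submersion with integrable horizontal distribution, so O'Neill's formula gives
$$\operatorname{scal}(G+e)=\operatorname{scal}G+\operatorname{scal}e-\operatorname{tr}_e\Delta_Ge+\tfrac34|\nabla^Ye|^2-\tfrac14|\operatorname{tr}_e\nabla^Ye|^2 .$$
Now apply the chain rule. ∎

In particular, compactly supported isotopies give concordances, and $\sigma$ is well defined.

**Lemma 2.2.** *Let $\varepsilon>0$ and let $Z$ be compact, with possibly empty boundary. Let $e_\partial$ be a metric on $\partial Z$ with $\operatorname{scal}e_\partial>-\varepsilon$. Then $Z$ has a metric with $\operatorname{scal}>-\varepsilon$ that equals $e_\partial+dr^2$ near the boundary. After attaching a long cylinder to the boundary, any two such metrics are joined by a smooth path of such metrics.*

*Proof.* Multiplying a metric by $\mu^2\ge1$ preserves the condition $\operatorname{scal}>-\varepsilon$. For large $\mu$, it forces this condition on any given compact family of metrics.

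For existence, take any metric with the required collar and scale it up. For connectedness, scale the first metric up, follow the straight segment to the scaled second metric, and scale down.

In both cases the boundary metrics that occur have the form $\mu^2e_\partial$, with $\mu$ in a compact subset of $[1,\infty)$. Attach the collar $\partial Z\times[0,L]$ with metric
$$\big(1+(\mu-1)\zeta(r/L)\big)^2e_\partial+dr^2,$$
where $\zeta:[0,1]\to[0,1]$ equals $1$ near $0$ and $0$ near $1$. By Lemma 2.1, this has $\operatorname{scal}>-\varepsilon$ for large $L$, uniformly in $\mu$. ∎

The third lemma is a pointwise form of a familiar fact: a small circle factor can be capped off along a hypersurface, whatever the mean curvature of that hypersurface. Compare the constructions for circle actions in [Be, Wi].

Put $\beta(r)=e^{-1/r}$ for $r>0$ and $\beta(r)=0$ for $r\le0$.

**Lemma 2.3.** *Let $Y$ be a Riemannian manifold and $\rho:Y\to\mathbb R$ a smooth function. Suppose that on $\{|\rho|\le1/C\}$,*
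$$1/C\le|d\rho|\le C,\qquad|\nabla^2\rho|\le C,\qquad|\mathrm{Ric}|\le C .$$
*If $a>0$ is sufficiently small, depending only on $C$ and $\dim Y$, then*
$$H_a=\{(y,w)\in Y\times\mathbb R^2:\ \beta(\rho(y)+a)+|w|^2=\beta(a)\}$$
*is a smooth hypersurface, and $\operatorname{scal}_{H_a}(y,w)\ge\operatorname{scal}_Y(y)$.*

*Proof.* Let $F=\beta(\rho+a)+|w|^2$. On $H_a$ we have $\rho\le0$, and $w=0$ only where $\rho=0$. Hence $\nabla F=\beta'\nabla\rho+2w$ does not vanish on $H_a$.

Where $\rho\le-a$, the hypersurface agrees to infinite order with the product of $Y$ and a circle, so equality holds. Assume therefore that $-a<\rho\le0$.

Put $v_0=\nabla\rho/|\nabla\rho|$, and choose an orthonormal basis $v_1,v_2$ of $\mathbb R^2$ with $w=|w|v_1$. The unit normal is $\nu=\sin\vartheta\,v_0+\cos\vartheta\,v_1$ for some $\vartheta$. The second fundamental form is $(S+E)/|\nabla F|$, where
$$S=(\beta''d\rho^2+2|dw|^2)|_{\nu^\perp},\qquad E=\beta'\,\nabla^2\rho|_{\nu^\perp}.$$
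The form $S$ has eigenvalue $2$ on $v_2$. On $\cos\vartheta\,v_0-\sin\vartheta\,v_1$ it has eigenvalue
$$\lambda=\beta''|d\rho|^2\cos^2\vartheta+2\sin^2\vartheta\ \ge\ \min(\beta''/C^2,\,2),$$
where $\beta''>0$ because $a$ is small. Its other eigenvalues vanish. Thus $(\operatorname{tr}S)^2-|S|^2=4\lambda$.

We also have $|E|\le C\beta'$ and $|\nabla F|^2\mathrm{Ric}(\nu,\nu)=\beta'^2\,\mathrm{Ric}(\nabla\rho,\nabla\rho)$. The Gauss equation gives
$$|\nabla F|^2(\operatorname{scal}_{H_a}-\operatorname{scal}_Y)\ \ge\ 4\lambda-C'(1+\lambda)\beta'-C'\beta'^2,$$
with $C'$ depending only on $C$ and $\dim Y$.

As $r\downarrow0$, both $\beta'(r)$ and $\beta'(r)/\beta''(r)=r^2/(1-2r)$ tend to zero. Since $0<\rho+a\le a$, it follows that $\beta'/\min(1,\lambda)\to0$ uniformly as $a\to0$. So the right-hand side is positive for small $a$. ∎

## 3. The transplantation theorem

Let $X$ be the product of a closed manifold and a Euclidean space, possibly of dimension zero. Fix a reference product metric on $X\times\mathbb R^p$ that is standard on the Euclidean factors. A family of metrics on $X\times\mathbb R^p$ is *bounded* if its members are uniformly bi-Lipschitz to the reference metric and have uniformly bounded derivatives of each order.

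A *pair* on a manifold $N$ consists of a smooth map $f:N\to\mathbb R^p$ and a smooth positive semidefinite symmetric 2-tensor $\kappa$ such that
$$h=\kappa+\textstyle\sum_i df_i^2$$
is positive definite. For a metric $G$ on $X\times\mathbb R^p$ and $s\in\mathbb R^p$, put
$$P_s(G)=(\mathrm{id}_X\times(f+s))^*G+\kappa .$$
This is a Riemannian metric on $X\times N$. Directly from the definition,
$$G=g_y+|dy|^2\quad\Longrightarrow\quad P_s(G)=g_{f+s}+h. \tag{3.1}$$

**Theorem 3.1.** *Let $N=N_1\times\dots\times N_p$, where each $N_i$ is closed of dimension at least $3$. Let $\mathcal G$ be a bounded family of metrics on $X\times\mathbb R^p$, and let $\varepsilon>0$. There is a pair $(f,\kappa)$ on $N$ with $\operatorname{scal}h>-\varepsilon$ such that*
$$\operatorname{scal}_{P_s(G)}(x,z)>\operatorname{scal}_G(x,f(z)+s)-\varepsilon \tag{3.2}$$
*for all $G\in\mathcal G$, $s\in\mathbb R^p$ and $(x,z)\in X\times N$.*

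*Proof.* **Step 0: reductions.** It suffices to treat $p=1$. Indeed, apply that case to $N_p$, with $X\times\mathbb R^{p-1}$ in place of $X$. The resulting metrics form a bounded family on $(X\times N_p)\times\mathbb R^{p-1}$. Repeat, using $\varepsilon/p$ each time. The functions obtained are the components of $f$, and $\kappa$ is the sum of the tensors.

So let $p=1$ and $m=\dim N\ge3$. Enlarge $\mathcal G$ so that it contains the reference product metric and is invariant under translations and reflection of $\mathbb R$. It remains bounded. It now suffices to prove (3.2) for $s=0$. Applied to the product metric, (3.2) gives $\operatorname{scal}h>-\varepsilon$.

Call a pair on a compact manifold *good* if it satisfies (3.2). This is a local condition. It is preserved by adding a constant to $f$ and by changing the sign of $f$.

Call a pair on a cobordism *cylindrical at the ends* if it has the form $(t,e)$ on a collar $\Sigma\times(\text{interval})$ of each end. Here $t$ increases in the direction of the cobordism, and $e$ is a fixed metric on $\Sigma$. For a good pair, $\operatorname{scal}e>-\varepsilon$.

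**Step 1: a model handle of index $j\le m-2$.** Write
$$x=(x_-,x_+)\in\mathbb R^j\times\mathbb R^{m-2-j},\qquad r=|x|,\qquad q(x)=|x_+|^2-|x_-|^2 .$$
Let $D=\{r\le3\}$ and $J=[-1,1]$. Choose smooth functions as follows:

- $\chi:[0,3]\to[0,1]$ equals $1$ on $[0,1]$ and $0$ on $[2,3]$.
- $\tau:J\to[-\frac12,\frac12]$ is nondecreasing, equals $t$ for $|t|\le\frac14$, and equals $\pm\frac12$ near $\pm1$.

Define
$$\rho(x,t)=\chi(r)\big(q(x)-\tau(t)\big)+(1-\chi(r))\,q(x)/r^2,$$
$$U=\{(x,t,w)\in D\times J\times\mathbb R^2:\ \rho(x,t)+|w|^2=0\}.$$

We claim that $d\rho\ne0$ wherever $|\rho|\le\frac18$. For $r\le1$, a critical point has $x=0$ and $\tau'=0$, so $|\rho|\ge\frac14$ there. For $r\ge1$, write $x=r\omega$. Then
$$\rho=(\chi r^2+1-\chi)\,q(\omega)-\chi\tau .$$
If $|\rho|\le\frac18$, then $|q(\omega)|\le\frac58$. The only critical values of $q$ on the unit sphere are $\pm1$, so $\partial_\omega\rho\ne0$. This proves the claim.

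It follows that $U$ is a compact $m$-manifold with corners, with the following properties.

- The function $t$ has exactly one critical point on $U$, the origin. Near it, $t=-|x_-|^2+|x_+|^2+|w|^2$. So it is nondegenerate of index $j$.
- On $U\cap\{r\ge1\}$, the map $(r,t)$ is a proper submersion, hence a trivial bundle. The part $r\ge2$ is the product $\Lambda\times[2,3]\times J$, where $\Lambda=\{(\omega,w):q(\omega)+|w|^2=0\}$.
- The bottom level $U_-=U\cap\{t=-1\}$ is diffeomorphic to $S^{j-1}\times D^{m-j}$. Indeed, its part with $r\le1$ is
$$|x_-|^2=\tfrac12+|x_+|^2+|w|^2,\qquad 2|x_+|^2+|w|^2\le\tfrac12,$$
and the rest is a collar. Its core sphere bounds the descending disc $\{x_+=0,\ w=0\}$, which is framed by $(x_+,w)$.

For $j=0$, the manifold $U$ is a disc, and $\Lambda$ and $U_-$ are empty.

Now let $T$ be an elementary cobordism of index $j$ with incoming boundary $\Sigma$. Use the attaching map to embed $U_-$ in $\Sigma$, and let $\Sigma_0$ be the closure of the complement. An elementary cobordism is determined by its framed attaching sphere [Mi, §3]. Hence
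$$T\cong(\Sigma_0\times J)\cup_{\Lambda\times J}U. \tag{3.3}$$

**Step 2: a good pair on $T$.** Give $D$ a torpedo metric
$$b=dr^2+\varphi(r)^2g_{S^{m-3}},$$
where $\varphi$ is concave, $\varphi=r$ near $0$, and $\varphi=1$ for $r\ge2$. For $m=3$ this is the flat interval. In all cases $\operatorname{scal}b\ge0$.

Apply Lemma 2.3 to $Y=X\times J\times D$, with the metric $G+b$ and the function $\rho$. By Step 1 and the boundedness of $\mathcal G$, one constant $C$ works for all $G\in\mathcal G$. Hence so does one value of $a$. The resulting hypersurface is $X\times U_a$, where
$$U_a=\{\beta(\rho+a)+|w|^2=\beta(a)\}\subset D\times J\times\mathbb R^2 .$$

We can write $\beta(\rho+a)-\beta(a)=\rho\,\psi(\rho)$ with $\psi$ smooth and positive. So
$$(x,t,w)\mapsto(x,t,\sqrt{\psi(\rho)}\,w)$$
is a diffeomorphism $U\to U_a$ that preserves $x$ and $t$.

On $U$, let $f=t$, and let $\kappa$ be the pullback of $b+|dw|^2$ under this diffeomorphism. Then $P_0(G)$ is exactly the induced metric on $X\times U_a$. By Lemma 2.3,
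$$\operatorname{scal}P_0(G)\ge\operatorname{scal}G+\operatorname{scal}b\ge\operatorname{scal}G. \tag{3.4}$$

For $r\ge2$, the function $\rho$ is independent of $r$ and $t$. So there $\kappa=e_\Lambda+dr^2$ for a metric $e_\Lambda$ on $\Lambda$. Applying (3.4) to the product metric shows that $\operatorname{scal}e_\Lambda\ge0$.

By Lemma 2.2, $\Sigma_0$ has a metric $e$ with $\operatorname{scal}e>-\varepsilon$ and product boundary $e_\Lambda$. On $\Sigma_0\times J$ use the pair $(t,e)$. It is good, because there $P_0(G)=G+e$.

The two pairs fit together smoothly in (3.3), and give a good pair on $T$. It is cylindrical at the ends, because $\tau$ is constant near $\pm1$.

**Step 3: the remaining indices.** Suppose $j\ge m-1$. Turned upside down, $T$ has index $m-j\le1\le m-2$. Apply Step 2 and change the sign of $f$. This is where $m\geq3$ is essential.

**Step 4: assembly.** Use a Morse function to write $N$ as a composite of elementary cobordisms. Give each of them a good pair that is cylindrical at the ends.

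A hypersurface $\Sigma$ between two consecutive pieces inherits two metrics with $\operatorname{scal}>-\varepsilon$. By Lemma 2.2, join them by a path $(e_u)_{u\in[0,1]}$ of such metrics, constant near its ends. Insert a cylinder $\Sigma\times[0,L]$ with the pair $(t,e_{t/L})$. On it,
$$P_0(G)=G+e_{t/L}.$$
The quantities $|dt|_G$ and $|\Delta_Gt|$ are bounded uniformly over $\mathcal G$. So by Lemma 2.1, this pair is good for large $L$.

Inserting cylinders does not change the diffeomorphism type of $N$. After adding constants to the functions, all the pairs fit together to give a good pair on $N$. ∎

## 4. Proofs of Theorem A and Corollary E

*Proof of Theorem A.* Let $G$ be a concordance on $M\times\mathbb R$. It is bounded, because it is cylindrical outside a compact set. Apply Theorem 3.1 with $0<\varepsilon<\inf\operatorname{scal}G$.

Then $s\mapsto P_s(G)$ is a smooth path in $\mathcal R^+(M\times N)$. Since $f$ is bounded, (3.1) shows that this path equals $g_0+h$ for $s\ll0$ and $g_1+h$ for $s\gg0$.

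Let $c=\min_i\min_M\operatorname{scal}g_i$, so that $c>\varepsilon$. Both $h$ and $h_0$ have scalar curvature greater than $-c$. By Lemma 2.2, they are joined by a path of such metrics. Hence $g_i+h$ is isotopic to $g_i+h_0$ for $i=0,1$. ∎

*Proof of Corollary E.* Lift a psc metric on $M\times S^1$ to a metric $G$ on $M\times\mathbb R$. It is bounded, and $\inf\operatorname{scal}G>0$. By Theorem 3.1, $P_0(G)$ is psc for a suitable pair. ∎

## 5. Proof of Theorem B

Part (1) is trivial for $k=0$. By grouping factors, we may assume $p=k$ in part (1) and $p=k+1$ in part (2).

### Changing the metric on $N$

Theorem 3.1 supplies its own metric $h$ on $N$, so we first explain how to pass from $h$ to $h_0$.

Suppose $\varepsilon\le\min\operatorname{scal}g$ and $\operatorname{scal}h>-\varepsilon$. By Lemma 2.2, choose a path $h_u$ from $h_0$ to $h_1=h$ with $\operatorname{scal}h_u>-\varepsilon$. The path $g+h_u$ gives a change of base point
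$$\Theta:\pi_k(\mathcal R^+(M\times N),g+h)\to\pi_k(\mathcal R^+(M\times N),g+h_0).$$

Concretely, let $\zeta:\mathbb R^k\to[0,1]$ be compactly supported and equal to $1$ near $0$. Outside the support of a family, $\Theta$ replaces $h$ by $h_{\zeta(x/L)}$, for large $L$. By Lemma 2.1, the same recipe defines a map $\Theta$ on $\tilde\pi_k$, and $\Theta\sigma=\sigma\Theta$.

If $G$ represents an element of $\tilde\pi_k(M,g)$ and $\operatorname{scal}G\ge\varepsilon$, then the path $G+h_{u\zeta(x/L)}$, $u\in[0,1]$, shows that $\Theta[G+h]=[G+h_0]$. Similarly, $\Theta[g_x+h]=[g_x+h_0]$ if $\operatorname{scal}g_x\ge\varepsilon$ for all $x$.

It therefore suffices to prove each assertion with $h$ in place of $h_0$, where $\varepsilon$ is small in terms of the given data.

### Proof of (2)

Represent $\alpha_i$ by a family $(g^i_x)$. Rescale the parameter so that the families vary slowly. By Lemma 2.1, the metrics
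$$G^i_{x,u}=g^i_{x+uy}+|dy|^2+dt^2\qquad(x\in\mathbb R^k,\ u\in[0,1])$$
on $M\times\mathbb R^k_y\times\mathbb R_t$ then have a common positive lower bound for their scalar curvature. Moreover, $g^i_y+|dy|^2$ represents $\sigma(\alpha_i)$. Let $G$ be a concordance between these two representatives.

The metrics $G$ and $G^i_{x,u}$ form a bounded family. Apply Theorem 3.1, with $\varepsilon$ smaller than the infimum of their scalar curvatures. Write $f=(f',f''):N\to\mathbb R^k\times\mathbb R$.

The metrics $P_{(x,t)}(G)$ are psc, and they equal $g+h$ for large $|x|$. As $t$ varies, they give a based homotopy between the families
$$x\mapsto g^0_{x+f'}+h\qquad\text{and}\qquad x\mapsto g^1_{x+f'}+h .$$
The psc metrics
$$P_0(G^i_{x,u})=g^i_{x+uf'}+h$$
give a based homotopy from $g^i_x+h$ to $g^i_{x+f'}+h$. Combining the three homotopies gives $[g^0_x+h]=[g^1_x+h]$. ∎

### Proof of (1)

We use a rotation trick. Let $G$ be a metric on $M\times\mathbb R^k$ representing $\xi$. For $\theta\in[0,\pi/2]$, let $G^\theta$ be the metric on $M\times\mathbb R^k_x\times\mathbb R^k_y$ obtained by pulling back the product of $G$ with Euclidean $\mathbb R^k$ under the orthogonal map
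$$(x,y)\mapsto(x\sin\theta+y\cos\theta,\ x\cos\theta-y\sin\theta).$$
These metrics form a bounded family. Apply Theorem 3.1 with $X=M\times\mathbb R^k_x$ and $2\varepsilon<\inf\operatorname{scal}G$.

Since $P_s(G^0)=P_s(G)+|dx|^2$, every metric $P_s(G)$ on $M\times N$ is psc. It equals $g+h$ for large $|s|$. So the family $s\mapsto P_s(G)$ defines a class
$$\alpha\in\pi_k(\mathcal R^+(M\times N),g+h).$$
We show that $\sigma(\alpha)=[G+h]$.

The metrics $K^\theta=P_0(G^\theta)$ on $M\times\mathbb R^k\times N$ have scalar curvature greater than $\varepsilon$. Explicitly,
$$K^\theta=\big(\mathrm{id}_M\times(x\sin\theta+f\cos\theta)\big)^*G+|\cos\theta\,dx-\sin\theta\,df|^2+\kappa .$$
For $\theta$ in a compact subset of $(0,\pi/2]$, they equal $g+|dx|^2+h$ outside a fixed compact set. Also $K^{\pi/2}=G+h$. Hence $[K^\theta]=[G+h]$ for every $\theta>0$.

For small $\theta>0$, the class $\sigma(\alpha)$ is represented by
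$$\bar K^\theta=P_{x\sin\theta}(G)+|dx|^2 .$$
The derivatives of $G$ are bounded, and the pair $(f,\kappa)$ is fixed. So the two formulas show that $K^\theta-\bar K^\theta=O(\theta)$ in the uniform $C^2$ norm, and that all these metrics lie in a bounded family.

For small $\theta$, the straight segment from $K^\theta$ to $\bar K^\theta$ therefore consists of psc metrics. It is constant outside a compact set. Thus $\sigma(\alpha)=[K^\theta]=[G+h]$. ∎

## 6. Proof of Theorem C

### Stolz's theorem

We recall the results of [St]; see also [RS, §5]. A $\gamma_M$-structure on a manifold is a lift of its stable tangent bundle to the tangential 2-type of $M$.

- If $M$ is spin, this amounts to a spin structure and a map to $B\pi_1M$.
- If the universal cover of $M$ is not spin, it amounts to a map to $B\pi_1M$ and an orientation twisted by the orientation character of $M$.

The group $R_m(\gamma)$ consists of bordism classes $[Z,e]$, where $Z$ is a compact $m$-manifold with a $\gamma$-structure and $e$ is a psc metric on $\partial Z$. A class vanishes if $Z$ is $\gamma$-bordant, relative to its boundary, to a psc manifold with product boundary $e$.

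**Theorem (Stolz [St, Theorem 1.1]).** *Let $W$ be a compact connected manifold of dimension $m\ge5$, and let $e$ be a psc metric on $\partial W$.*

**(S1)** *The metric $e$ extends to a psc metric on $W$ with product boundary if and only if $[W,e]=0$ in $R_m(\gamma_W)$.*

**(S2)** *Given one such extension $G_0$, the difference invariant*
$$G\mapsto i(G_0,G)=[W\times[0,1],\ G_0\cup(e+dt^2)\cup G]$$
*is a bijection from the concordance classes of extensions, relative to the boundary, onto $R_{m+1}(\gamma_W)$.*

**Lemma 6.1.** *For $M$ connected and $n\ge5$, there is a bijection $\delta:\tilde\pi_k(M,g)\to R_{n+k+1}(\gamma_M)$ that commutes with multiplication by $(B,h_B)$. For $k\ge1$, the composite $\delta\sigma$ is a homomorphism.*

*Proof.* For $k=0$ this is (S2). For $k\ge1$, we only need to exchange Euclidean ends for cylindrical ones.

Let $b$ be a torpedo metric on $D^k$. Let $\mathcal S$ be the set of relative concordance classes of psc metrics on $M\times D^k$ that agree with $g+b$ near the boundary. Call an auxiliary metric *large* if its scalar curvature exceeds $-\min\operatorname{scal}g$. Its product with $g$ is then psc.

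There is a large rotationally symmetric metric that starts as the unit cylinder and ends as a Euclidean end. There are also large rotationally symmetric annuli that continue a Euclidean ball of any sufficiently big radius and end as the unit cylinder. To obtain either, scale up any such transition and then use the slow collar from Lemma 2.2.

Attaching a fixed metric of the first kind, times $g$, defines a map $v:\mathcal S\to\tilde\pi_k(M,g)$. In the other direction, given $G$ on $M\times\mathbb R^k$, cut it at a big radius and attach an annulus of the second kind. Call the result $u(G)$.

*The map $v$ is surjective.* The metric $v(u(G))$ is $G$ with the Euclidean background replaced by a large metric $e$. This $e$ is Euclidean near infinity and on a centred ball containing the support of $G$. Replace its coefficients by $e_{ij}(x/\mu)$ and increase $\mu$ from $1$. For large $\mu$, interpolate linearly to the Euclidean metric. All these metrics are large, and they remain Euclidean on the ball. So $v[u(G)]=[G]$.

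*The map $v$ is injective.* Suppose $v[G_0]=v[G_1]$. Apply $u$ to a concordance between them. This shows that $G_0$ and $G_1$ become concordant after attaching a large annulus with unit cylindrical ends. By Lemma 2.2, this annulus can be deformed to a cylinder through large metrics. So $[G_0]=[G_1]$.

Put $\delta=i(g+b,\,\cdot\,)\circ v^{-1}$. It is a bijection by (S2). Since $B$ is simply connected and spin, $\gamma_{M\times B}=\gamma_M$. Since $h_B$ is scalar-flat, we may use the same annuli for $M\times B$. So $\delta$ commutes with multiplication by $B$.

Finally, $\sigma$ takes sums to juxtapositions. Apply $u$ to the juxtaposition of $v(G_1)$ and $v(G_2)$. The result consists of $G_1$ and $G_2$ glued into $M\times Z$, where $Z$ is a disc with two holes and carries a large metric with product boundary. If we glue in two copies of $g+b$ instead, the result is concordant to $g+b$ by Lemma 2.2.

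In the difference invariant of these two metrics, the part $M\times Z\times[0,1]$ carries a product psc metric and may be discarded. What remains is $i(g+b,G_1)+i(g+b,G_2)$. So $\delta\sigma$ is additive. ∎

*Proof of Theorem C.* By Theorem B with $N=B^k$ and $N=B^{k+1}$, the maps $\sigma$ induce a bijection on colimits. Together with Lemma 6.1, this gives
$$\pi_k\big(\mathcal R^+(M)[B^{-1}]\big)=\operatorname*{colim}_j\pi_k\mathcal R^+(M\times B^j)\cong\operatorname*{colim}_j\tilde\pi_k(M\times B^j)\cong R_{n+k+1}(\gamma_M)[B^{-1}].$$
The composite is additive for $k\ge1$. Base points that first appear at a later stage are covered by replacing $M$ with $M\times B^j$.

Now suppose the universal cover of $M$ is not spin. Then the product of a $\gamma_M$-manifold with any oriented manifold is again a $\gamma_M$-manifold.

The group $\Omega_8^{SO}$ is generated by $\mathbb{CP}^4$ and $\mathbb{CP}^2\times\mathbb{CP}^2$. So there is an oriented bordism from $B$ to a psc manifold $(Q,h_Q)$. Extend $h_B$ and $h_Q$ to a collared metric on this bordism and scale it up. For any $[Z,e]$ and large $\mu$, we obtain
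$$[Z\times B,\ e+\mu^2h_B]=[Z\times Q,\ e+\mu^2h_Q].$$
Each side is independent of $\mu>0$, because changing $\mu$ is an isotopy of the boundary metric. For small $\mu$, the boundary metric on the right extends to a product psc metric on $Z\times Q$. So multiplication by $B$ is zero, and all the homotopy groups vanish. ∎

## 7. Proof of Theorem D

The implication (1)⇒(2) is Theorem A, and (2)⇒(3) follows from Lemma 2.1. For (3)⇒(1), apply the following proposition to $M\times T^2$, to $M\times S^1$ and to $M$ in turn. It is a relative form of the Schoen–Yau hypersurface argument. For the absolute form, compare [Rä].

**Proposition 7.1.** *Let $M^n$ be closed, connected and oriented, with $4\le n\le9$, and let $g_0,g_1\in\mathcal R^+(M)$. If $g_0+d\theta^2$ and $g_1+d\theta^2$ are concordant on $M\times S^1$, then $g_0$ and $g_1$ are concordant.*

We use the following theorem of Chodosh, Mantoulidis, Schulze and Wang [CMSW, Theorem 1.2]. Take a closed oriented Riemannian manifold of dimension at most $11$ and a nonzero integral homology class of codimension one. Then, after an arbitrarily $C^\infty$-small perturbation of the metric, every minimising current in that class is a sum of disjoint smooth closed oriented hypersurfaces with integer multiplicities.

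*Proof.* **Step 1: a hypersurface with nearly cylindrical necks.** Let $G$ be a concordance on $M\times S^1\times[0,1]$ with $\operatorname{scal}G\ge4c>0$. Double it, and insert two cylinders with metrics $g_i+d\theta^2+dt^2$ over intervals $I_0,I_1$ of length $L$. This gives a psc metric on $M\times S^1\times C_L$, where $C_L$ is a circle.

Perturb this metric by less than $L^{-2}$ in $C^5$, so that a minimiser $T_L$ in the class $[M\times\mathrm{pt}\times C_L]$ is smooth. Put $v_i=\operatorname{vol}(M,g_i)$. Comparison with $M\times\mathrm{pt}\times C_L$ shows that the mass of $T_L$, in the unperturbed metric, is at most $L(v_0+v_1)+O(1)$.

Let $\omega_i$ be the volume form of $g_i+dt^2$. The projection of $T_L$ to $M\times C_L$ has degree one. So the integral of $\omega_i$ over the part of $T_L$ above a subinterval of $I_i$ is $v_i$ times the length of that subinterval. Consequently, the nonnegative measure $\|T_L\|-\omega_i|_{T_L}$ has total mass $O(1)$ above $I_i$. Hence it has mass $O(L^{-1/2})$ above some subinterval of length $\sqrt L$.

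Centre at this subinterval and let $L\to\infty$ along a subsequence. The currents converge to a minimising cycle in $M\times S^1\times\mathbb R$ that is calibrated by $\omega_i$. Such a cycle is a sum of slices $M\times\{\theta\}\times\mathbb R$ with positive multiplicities. Since the degree is one, it is a single slice. By Allard's theorem and elliptic estimates, the convergence is graphical and $C^3$ on compact sets.

Fix a large $\ell$. For suitable large $L$, each $I_i$ therefore contains an interval of length $2\ell$ above which $T_L$ is a single graph, arbitrarily $C^3$-close to a slice.

**Step 2: a psc cobordism from $g_0$ to $g_1$.** Stability and the Gauss equation give, on each component of $T_L$,
$$\int2|\nabla\phi|^2+\operatorname{scal}\cdot\phi^2\ \ge\ (4c-o(1))\int\phi^2 .$$
Change the induced metric slightly in $C^2$ above the two chosen intervals, so that it equals $g_i+dt^2$ on their middle halves. Put $A=4n/(n-1)>2$. For large $L$, the changed metric satisfies
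$$\mathcal Q(\phi):=\int A|\nabla\phi|^2+\operatorname{scal}\cdot\phi^2\ \ge\ 3c\int\phi^2 .$$

Cut at the two midpoints, and let $V$ be the part on the side containing the original concordance. Replace closed components of higher multiplicity by parallel copies. Let $\hat V$ be $V$ with infinite cylinders attached.

Choose $\chi_1^2+\chi_2^2=1$ on $\hat V$, with $\chi_1$ supported in the interior of $V$, $\chi_2$ supported in the exact cylinders, and $|\nabla\chi_j|=O(1/\ell)$. Then for large $\ell$,
$$\mathcal Q(\phi)=\mathcal Q(\chi_1\phi)+\mathcal Q(\chi_2\phi)-A\int\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)\phi^2\ \ge\ 2c\int\phi^2 .$$
So the conformal Laplacian $\mathcal L=-A\Delta+\operatorname{scal}$ of $\hat V$ is positive and invertible on $L^2$.

Choose a smooth function $F>0$ that equals $\operatorname{scal}$ on the ends, and solve $\mathcal Lv=F-\operatorname{scal}$ with $v\in L^2$. By elliptic estimates, $v$ and its derivatives tend to zero at infinity.

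The function $u=1+v$ satisfies $\mathcal Lu=F$. Testing against $\min(u,0)$ shows that $u\ge0$. At a zero of $u$ we would have $\mathcal Lu\le0$, so in fact $u>0$.

Cut $v$ off far along the ends. This preserves $u>0$ and $\mathcal Lu>0$. Multiplying the metric by $u^{4/(n-1)}$ now gives a psc metric on $V$ with product boundary $g_0\sqcup g_1$.

**Step 3: the bordism class of $V$.** After reparametrising the interval and applying an isotopy, $V$ is a cooriented hypersurface in $M\times S^1\times[0,1]$ that meets both ends in $M\times\{1\}$. It is dual to the class of the map $e^{i\theta}$.

So $V$ is the regular preimage of $1$ under a map $e^{i(\theta+\eta)}$, where $\eta$ is a real function that is constant near each end. Deform $\eta$, relative to the ends, to a function of $t$ alone, and make the homotopy transverse to $1$. This gives a bordism, relative to the boundary, from $V$ to a copy of $M\times[0,1]$.

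The bordism has trivial normal bundle in $M\times S^1\times[0,1]^2$. So its stable tangent bundle is pulled back from $M$, and it is a $\gamma_M$-bordism. By Step 2,
$$[M\times[0,1],\ g_0\sqcup g_1]=0\quad\text{in }R_{n+1}(\gamma_M).$$
Since $n+1\ge5$, (S1) provides a concordance from $g_0$ to $g_1$. ∎
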